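\documentclass[11pt]{article}
\usepackage[total={7in, 8in}]{geometry}
\usepackage{amsmath, amsthm, amssymb, enumitem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{example}{Example}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Span}{\operatorname{span}}
\newcommand{\cc}{\mathsf{c}}
\newcommand{\sn}{\mathsf{s}}

\title{A sharp sup-norm estimate for convolution powers of complex-valued functions on the discrete Heisenberg group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The normalized convolution powers of a finitely supported complex-valued function on $\Z^d$ decay at a polynomial rate, and so do those of a symmetric random walk on any infinite group of polynomial growth. In this article, we show that these two facts have no common generalization, and we find what replaces them on the discrete Heisenberg group $\HH$. Every finitely supported $\phi:\HH\to\C$ of operator norm one, other than a point mass, satisfies $\|\phi^{(n)}\|_\infty\leq C(\log n)^{-2}$. This rate is attained by a graph Laplacian, and the rate $n^{-\mu}$ occurs for every real $0<\mu\leq 1/6$. It follows that polynomial decay characterizes the virtually abelian groups among the groups of polynomial growth, and that both parts of the Lott--L\"uck conjecture on Novikov--Shubin invariants fail for $\HH$.
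\end{abstract}

\section{Introduction}

Let $G$ be a countable group with identity $\id$. We denote by $\C[G]$ the algebra of finitely supported functions $\phi:G\to\C$ with the convolution product and the involution $\phi^*(g)=\overline{\phi(g^{-1})}$. We identify $g\in G$ with its point mass, write $1$ for the unit, and denote the $n$th convolution power of $\phi$ by $\phi^{(n)}$. The norm of the operator $\psi\mapsto\phi\ast\psi$ on $\ell^2(G)$ is written $\|\phi\|$. On $\Z^d$ this is $\sup|\widehat\phi|$, so $\|\phi\|=1$ is the usual normalization.

The most basic question about convolution powers is how quickly $\|\phi^{(n)}\|_\infty$ decays. On $\Z$, it was answered by Randles and Saloff-Coste \cite{RSC15}, following \cite{DSC}: unless $\phi$ is a point mass, the rate is $n^{-1/m}$ for an integer $m\geq2$. On $\Z^d$, they obtained the rate $n^{-\mu_\phi}$ when $|\widehat\phi|$ is maximized only at points of positive homogeneous type \cite{RSC17}. Bui and Randles \cite{BR} proved a corresponding upper bound, on compact sets, for a class of points of imaginary homogeneous type. Later developments are in \cite{R,ARV}. In all of this work the decay is polynomial, and the exponent is the homogeneous order of a group of dilations. For semi-elliptic leading terms it is a rational number $\sum_j 1/(2m_j)$.\\

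\noindent The model for this theory is the random walk, for which commutativity is irrelevant to the rate of decay. If $G$ has polynomial growth of degree $D$, then $\|\phi^{(n)}\|_\infty\asymp n^{-D/2}$ for every finitely supported symmetric probability measure whose support generates $G$; see \cite{HSC}. At large scales these groups resemble homogeneous groups, which carry dilations and a polar-coordinate formula \cite{FS} much like that of \cite{BR}. One therefore expects the complex theory to extend to them. The first case to consider is the discrete Heisenberg group
\begin{equation*}
\HH=\langle x,y,z\;:\; yx=xyz,\ xz=zx,\ yz=zy\rangle .
\end{equation*}
We shall see that the expectation is false. Our main result is the estimate which does hold on $\HH$. It makes no assumption on the structure of $\phi$.

\begin{theorem}\label{thm:Main}
Let $\phi\in\C[\HH]$ have $\|\phi\|=1$ and at least two points in its support. Then there is a constant $C$ for which
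\begin{equation*}
\|\phi^{(n)}\|_\infty\leq \frac{C}{(\log n)^2}
\end{equation*}
for all $n\geq 2$.
\end{theorem}

\noindent The next theorem shows that this rate is optimal, and that polynomial rates, when they occur, need not be rational.

\begin{theorem}\label{thm:Examples}
\begin{enumerate}[label=(\alph*)]
\item Let $S=\{x,x^{-1},y,y^{-1},x^{-1}y,y^{-1}x\}$ and define
\begin{equation*}
\phi(g)=\begin{cases} 2/3 & g=\id\\ -1/9 & g\in S\\ 0&\mbox{otherwise}\end{cases}
\end{equation*}
for $g\in\HH$. Then $\|\phi\|=1$ and $\|\phi^{(n)}\|_\infty=\phi^{(n)}(\id)\asymp(\log n)^{-2}$ for $n\geq2$.
\item For each real number $0<\mu\leq 1/6$, there is a real-valued symmetric $\phi\in\C[\HH]$ with $\|\phi\|=1$ and $\|\phi^{(n)}\|_\infty=\phi^{(n)}(\id)\asymp n^{-\mu}$.
\end{enumerate}
\end{theorem}

\noindent The function in (a) is the normalized Laplacian of a Cayley graph of $\HH$. The same formula on $\Z^2$ gives a function with two points of positive homogeneous type, whose powers decay like $n^{-1}$.\\

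\noindent Theorem \ref{thm:Main} comes from an estimate for spectral measures. Call $h\in\C[G]$ \textbf{positive} if convolution by $h$ is a positive operator. Its \textbf{spectral measure} $m_h$ is the compactly supported probability measure on $[0,\infty)$ with moments $h^{(n)}(\id)$, and we put $F_h(\lambda)=m_h([0,\lambda])$.

\begin{theorem}\label{thm:Spectral}
For each non-zero $a\in\C[\HH]$, there is a constant $C$ for which
\begin{equation*}
F_{a^*a}(\lambda)\leq\frac{C}{\log^2(1/\lambda)}
\end{equation*}
for all $0<\lambda\leq1/2$. For $a=1+x+y$, the reverse inequality holds with another positive constant.
\end{theorem}

\noindent We record two corollaries. For the first, say that $G$ has \textbf{polynomial decay} if the following holds: whenever $\phi\in\C[G]$ has $\|\phi\ast\psi\|_2<\|\psi\|_2$ for all non-zero $\psi\in\ell^2(G)$, there are $C,\mu>0$ with $\|\phi^{(n)}\|_\infty\leq Cn^{-\mu}$ for all $n$.

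\begin{corollary}\label{cor:Dichotomy}
A finitely generated group of polynomial growth has polynomial decay if and only if it is virtually abelian.
\end{corollary}

\noindent For the second, recall that the \textbf{Novikov--Shubin invariant} of a positive $h$ is
\begin{equation*}
\liminf_{\lambda\to0^+}\frac{\log\left(F_h(\lambda)-F_h(0)\right)}{\log\lambda}.
\end{equation*}
For a matrix over $\C[G]$, one adds the spectral measures of the diagonal entries of the spectral resolution. In its algebraic form, a conjecture of Lott and L\"uck \cite{LL,Luck} asserts that this invariant is positive and rational (or infinite) for every matrix over $\Z[G]$. It is true on $\Z^d$ \cite{Lott}. Counterexamples were found by Grabowski \cite{Grabowski} on wreath products, and by Kotowski and Vir\'ag \cite{KV} on lamplighter groups and lattices in Sol, where the law $\log^{-2}(1/\lambda)$ also appears. Those groups have exponential growth. We know of no earlier counterexample on a nilpotent group.

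\begin{corollary}\label{cor:NS}
There is a positive element of $\Z[\HH]$ whose Novikov--Shubin invariant is $0$, and a positive $2\times2$ matrix over $\Z[\HH]$ whose Novikov--Shubin invariant is $2/(17+2\sqrt2)$.
\end{corollary}

\noindent Let us compare Theorem \ref{thm:Spectral} with related results. The classical determinant argument \cite{CS,Luck} gives $F_{a^*a}(\lambda)=O(1/\log(1/\lambda))$, and on some groups the exponent $1$ cannot be improved \cite{Grabowski}. On $\HH$, the function $F_{a^*a}$ is the integrated density of states of a quasi-periodic operator on $\Z$, averaged over its frequency $\alpha$. For $a=1+x+y$ and small $\alpha$, this operator has one approximate null vector in every $1/\alpha$ sites, accurate to $e^{-c/\alpha}$. Such vectors are well known: they are the pseudomodes of Trefethen and Chapman \cite{TC} and, in this case, the lowest Landau level of the honeycomb lattice. Their total weight below $\lambda=e^{-L}$ is $\int_0^{c/L}\alpha\,d\alpha\asymp L^{-2}$.

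The main work is to prove that no operator does worse. Estimates for the density of states which go beyond \cite{CS} commonly assume a positive Lyapunov exponent, as in \cite{GS}, and we have no such hypothesis. We use instead the concavity of the mean logarithm of a Gram determinant, together with a bound on the rank of a matrix of such determinants. This step plays the part of the avalanche principle in \cite{GS,BJ}. It is combined with averaging over shifts, an idea from \cite{BG}, and with an iteration in weak $L^s$ spaces of the frequency. We do not know whether Theorem \ref{thm:Main} holds on every torsion-free nilpotent group.\\

\noindent The article is organized as follows. Section \ref{sec:Banded} expresses spectral measures on $\HH$ through banded matrices. In Section \ref{sec:Application}, we deduce Theorem \ref{thm:Main} from Theorem \ref{thm:Spectral}, treat the examples, and prove the corollaries. Section \ref{sec:Proof} proves the upper bound in Theorem \ref{thm:Spectral}. The appendix collects the facts we need about trigonometric polynomials. The letters $C$ and $c$ denote positive constants which may change from line to line.

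\section{Spectral measures and banded matrices}\label{sec:Banded}

Let $\T=\mathbb{R}/\Z$, and write $|\cdot|$ for Haar measure on $\T$ and on $\T^2$. Given $\theta,\alpha\in\T$, put $\theta_j=\theta+j\alpha$ and define a unitary representation $\pi=\pi_{\theta,\alpha}$ of $\HH$ on $\ell^2(\Z)$ by
\begin{equation*}
(\pi(x)\psi)(j)=\psi(j-1),\qquad(\pi(y)\psi)(j)=e^{2\pi i\theta_j}\psi(j),\qquad\pi(z)\psi=e^{2\pi i\alpha}\psi.
\end{equation*}
Each element of $\HH$ is uniquely of the form $x^ky^lz^m$. Checking on these elements, we find that
\begin{equation}\label{eq:Trace}
\iint_{\T^2}\langle\pi(a)\delta_j,\delta_j\rangle\,d\theta\,d\alpha=a(\id)
\end{equation}
for all $a\in\C[\HH]$ and $j\in\Z$.

Let $h$ be a finite sum of elements $a^*a$ and put $H=\pi(h)$. This is a positive matrix, and there is an integer $r\geq1$, depending only on $h$, for which $H(i,j)=0$ whenever $|i-j|>r$. For a finite interval $I\subseteq\Z$, we denote by $H_I$ the corresponding principal block, and we write $H_n=H_{[0,n)}$. Observe that
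\begin{equation}\label{eq:Covariance}
H_{[j,j+n)}(\theta,\alpha)=H_n(\theta+j\alpha,\alpha).
\end{equation}
Let $N_n(\lambda)=N_n(\lambda;\theta,\alpha)$ be the number of eigenvalues of $H_n$ in $[0,\lambda]$, and set
\begin{equation*}
\mathcal N_n(\lambda)=\frac1n\iint_{\T^2}N_n(\lambda)\,d\theta\,d\alpha .
\end{equation*}

\begin{lemma}\label{lem:Counting}
For each $\lambda>0$,
\begin{equation*}
\limsup_{n\to\infty}\mathcal N_n(\lambda)\leq F_h(\lambda)\leq\liminf_{n\to\infty}\mathcal N_n(2\lambda).
\end{equation*}
\end{lemma}
\begin{proof}
Each $\mathcal N_n$ is the distribution function of a probability measure on $[0,\|h\|_1]$. We have $H_n^k(j,j)=H^k(j,j)$ unless $j$ is within $kr$ of an end of $[0,n)$. In view of \eqref{eq:Trace}, the moments of these measures converge to those of $m_h$, and so the measures converge weakly to $m_h$. The assertion follows by considering the closed set $[0,\lambda]$ and the relatively open set $[0,2\lambda)$.
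\end{proof}

\section{An application: Estimates for convolution powers}\label{sec:Application}

We begin with an inequality valid on any countable group.

\begin{lemma}\label{lem:Holder}
Let $\phi\in\C[G]$ have $\|\phi\|\leq1$ and put $b=1-\phi^*\ast\phi$. Then $b$ is positive and, for all $n\geq1$,
\begin{equation*}
\|\phi^{(n)}\|_\infty\leq F_b(n^{-1/2})+e^{-\sqrt n/2}.
\end{equation*}
\end{lemma}
\begin{proof}
Let $T$ and $U_g$ be the operators of left convolution by $\phi$ and $g$, and let $\tau(X)=\langle X\delta_\id,\delta_\id\rangle$ be the trace on the group von Neumann algebra. H\"older's inequality for traces \cite{FK} gives $|\tau(UT^n)|\leq\tau(|T|^n)$ for every unitary $U$ in this algebra. Hence
\begin{equation*}
|\phi^{(n)}(g)|=|\tau(U_g^*T^n)|\leq\int_{[0,1]}(1-t)^{n/2}\,m_b(dt),
\end{equation*}
and we split the integral at $t=n^{-1/2}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:Main}]
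Order the elements $x^ky^lz^m$ lexicographically by $(k,l,m)$. This order is invariant under left and right multiplication. If $g_0<g_1$ are the least and greatest points of the support of $\phi$, it follows that $(\phi^*\ast\phi)(g_0^{-1}g_1)=\overline{\phi(g_0)}\phi(g_1)\neq0$. Thus $b=1-\phi^*\ast\phi$ is non-zero. By virtue of Theorem \ref{thm:Spectral}, $F_b(\lambda)=F_{b^*b}(\lambda^2)\leq C/\log^2(1/\lambda)$ for small $\lambda$, and Lemma \ref{lem:Holder} completes the proof.
\end{proof}

\subsection{Examples}

Suppose that $h$ is positive, that $F_h(\lambda)>0$ for all $\lambda>0$, and that $\Lambda\geq\max\{2,\|h\|\}$. Then $\phi=1-h/\Lambda$ is positive and has norm one. Its powers are positive definite functions, and so
\begin{equation}\label{eq:Laplace}
\|\phi^{(n)}\|_\infty=\phi^{(n)}(\id)=\int(1-t/\Lambda)^n\,m_h(dt)\geq\frac12F_h(1/n).
\end{equation}
In the two examples, we represent $\theta$ and $\alpha$ by real numbers with $|\alpha|\leq1/2$.

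\begin{example}\label{ex:Log}
Let $a=1+x+y$ and $h=a^*a$. Then $1-h/9$ is the function $\phi$ of Theorem \ref{thm:Examples}(a), and $A=\pi(a)$ is given by
\begin{equation*}
(A\psi)(j)=\psi(j-1)+(1+e^{2\pi i\theta_j})\psi(j).
\end{equation*}
Let $0<\alpha\leq1/100$. For $k\in\Z$, put $J_k=\{j:7/12\leq\theta_j-k\leq3/4\}$, and let $\psi_k$ be a non-zero function supported on $J_k$ with $(A\psi_k)(j)=0$ whenever $j-1,j\in J_k$. For such $j$,
\begin{equation*}
\frac{|\psi_k(j)|}{|\psi_k(j-1)|}=\frac1{2|\cos\pi\theta_j|}.
\end{equation*}
This ratio is at least $1$ for $\theta_j-k\leq2/3$, and at most $1$ afterwards. It exceeds $1.3$ when $\theta_j-k\leq5/8$, and it is less than $0.83$ when $\theta_j-k\geq17/24$. Each of the last two ranges contains at least $1/(24\alpha)-2$ such points $j$. Consequently, $|\psi_k|\leq Ce^{-c/\alpha}\|\psi_k\|_2$ at both ends of $J_k$, and therefore
\begin{equation*}
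\|A\psi_k\|_2\leq Ce^{-c/\alpha}\|\psi_k\|_2 .
\end{equation*}
The functions $\psi_k$ have disjoint supports, as do the functions $A\psi_k$, and at least $n\alpha-3$ of the sets $J_k$ lie in $[0,n)$. For large $L$, the min-max principle thus gives $N_n(e^{-L})\geq n\alpha-3$ whenever $0<\alpha\leq c/L$. By Lemma \ref{lem:Counting},
\begin{equation*}
F_h(e^{-L})\geq\int_0^{c/L}\alpha\,d\alpha=\frac{c^2}{2L^2}.
\end{equation*}
This is the lower bound in Theorem \ref{thm:Spectral}. Together with \eqref{eq:Laplace} and Theorem \ref{thm:Main}, it proves Theorem \ref{thm:Examples}(a).\qed
\end{example}

\begin{example}\label{ex:Power}
Given $0<\mu\leq1/6$, define $\beta\geq11/2$ by $\mu=2/(2\beta+1)$. We fix an integer $K\geq\beta+1$, and a positive integer $M$ will be chosen shortly. Writing $\cc(t)=2-2\cos2\pi t$ and $\sn(t)=\sin2\pi t$, we put
\begin{equation*}
P=\cc(\theta)+K^2\cc(\alpha),\qquad R=P-\beta\,\sn(\theta)\sn(\alpha),\qquad Q=R+M\cc(\alpha).
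\end{equation*}
These are Laurent polynomials in $y=e^{2\pi i\theta}$ and $z=e^{2\pi i\alpha}$ with real coefficients, so we may define
\begin{equation*}
a=Px^{-1}-Q\qquad\mbox{and}\qquad h=a^*a+(2-z-z^{-1})^K
\end{equation*}
in $\mathbb{R}[\HH]$. We claim that, if $M$ is large enough,
\begin{equation}\label{eq:PowerLaw}
F_h(\lambda)\asymp\lambda^\mu\qquad\mbox{for }0<\lambda\leq1.
\end{equation}
By \eqref{eq:Laplace} and an integration by parts, this proves Theorem \ref{thm:Examples}(b).

For $|\alpha|>1/100$ we have $H\geq\cc(1/100)^K$, so we may assume that $0<|\alpha|\leq1/100$. A subscript $j$ will indicate evaluation at $(\theta_j,\alpha)$. Since $\sn^2\leq\cc$, we have $|\sn(\theta)\sn(\alpha)|\leq P/(2K)$, and hence $1/2\leq R/P\leq3/2$. Define a positive sequence by $w_0=1$ and $w_{j+1}=w_jQ_j/P_j$. Then $A=\pi(a)$ is given by
\begin{equation}\label{eq:GroundState}
(A\psi)(j)=P_j\psi(j+1)-Q_j\psi(j)=P_jw_{j+1}\left(\frac{\psi(j+1)}{w_{j+1}}-\frac{\psi(j)}{w_j}\right).
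\end{equation}

To estimate $w$, split $\Z$ into the consecutive blocks $J_k$ on which the integer nearest to $\theta_j$ is constant, numbered from left to right. Let $j_k\in J_k$ be a point at which $\theta_j$ is closest to that integer, and put $\rho_j=1+|j-j_k|$ for $j\in J_k$. The block $J_k$ extends $1/(2|\alpha|)+O(1)$ to each side of $j_k$, and $P_j\asymp\alpha^2\rho_j^2$. We have
\begin{equation*}
P_{j+1}-P_j=2\sn(\theta_j)\sn(\alpha)+\cc(\alpha)\cos2\pi\theta_j\qquad\mbox{and}\qquad\left(\frac{\sn(\theta_j)\sn(\alpha)}{P_j}\right)^2\leq\frac{\cc(\alpha)}{P_j}\asymp\rho_j^{-2}.
\end{equation*}
Expanding the logarithms of $R_j/P_j$ and $P_{j+1}/P_j$, we obtain
\begin{equation*}
\log\frac{w_{j+1}P_{j+1}^{\beta/2}}{w_jP_j^{\beta/2}}=O(\rho_j^{-2})+\log\left(1+\frac{M\cc(\alpha)}{R_j}\right),
\end{equation*}
where the constants so far do not depend on $M$. The last term lies between $0$ and $CM\rho_j^{-2}$, and it is at least $\log(1+cM)$ at $j=j_k$. We may therefore fix $M$, independently of $\theta$ and $\alpha$, so that
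\begin{equation}\label{eq:Profile}
w_{j_{k+1}}\geq2w_{j_k}\qquad\mbox{and}\qquad w_{j+1}\asymp w_j\asymp w_{j_k}\rho_j^{-\beta}\quad\mbox{for }j\in J_k.
\end{equation}
Any larger $M$ would serve as well. We now make three observations about a finitely supported $\psi$ and its image $g=A\psi$.
\begin{enumerate}[label=(\roman*)]
\item By \eqref{eq:GroundState}, $\psi(j)=-w_j\sum_{i\geq j}g(i)/(P_iw_{i+1})$. By \eqref{eq:Profile},
\begin{equation*}
\sum_{j\in J_k}w_j^2\asymp w_{j_k}^2\qquad\mbox{and}\qquad\sum_{i\in J_l}(P_iw_{i+1})^{-2}\asymp w_{j_l}^{-2}|\alpha|^{-2\beta-1}.
\end{equation*}
Hence $\|\psi\|_{\ell^2(J_k)}\leq C|\alpha|^{-\beta-1/2}\sum_{l\geq k}2^{k-l}\|g\|_{\ell^2(J_l)}$, and so $\|g\|_2^2\geq c|\alpha|^{2\beta+1}\|\psi\|_2^2$.
\item Suppose that $\psi(j_k)=0$ for every $k$. Summing \eqref{eq:GroundState} outward from $j_k$, and noting that $w_j\leq Cw_i$ when $i$ lies between $j_k$ and $j\in J_k$, we find that $|\psi(j)|\leq C\alpha^{-2}\|g\|_{\ell^1(J_k)}$ on $J_k$. Thus $\|g\|_2^2\geq c\alpha^6\|\psi\|_2^2$.
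\item Let $\psi(j)=w_j\min\{1,\max\{0,2-8|\alpha||j-j_k|\}\}$ for a fixed $k$. Then $\psi$ and $g$ are supported in $J_k$, and $\|\psi\|_2\geq w_{j_k}$. By \eqref{eq:GroundState}, $g$ vanishes unless $\rho_j\asymp1/|\alpha|$, and there $|g|\leq Cw_{j_k}|\alpha|^{\beta+1}$. Thus $\|g\|_2^2\leq C|\alpha|^{2\beta+1}\|\psi\|_2^2$.
\end{enumerate}
Here $H=A^*A+\cc(\alpha)^K$ and $\cc(\alpha)^K\leq C|\alpha|^{2\beta+1}$. For small $\lambda$, the min-max principle turns (i), (ii) and (iii), respectively, into
\begin{equation*}
\begin{array}{ll}
N_n(\lambda)=0 &\mbox{if }|\alpha|>C\lambda^{\mu/2},\\[2pt]
N_n(\lambda)\leq n|\alpha|+3 &\mbox{if }|\alpha|>C\lambda^{1/6},\\[2pt]
N_n(\lambda)\geq n|\alpha|-3 &\mbox{if }0<|\alpha|<c\lambda^{\mu/2}.
\end{array}
\end{equation*}
We always have $N_n(\lambda)\leq n$. Integrating in $\alpha$ and appealing to Lemma \ref{lem:Counting}, we obtain $c\lambda^\mu\leq F_h(\lambda)\leq C(\lambda^\mu+\lambda^{1/6})$. Since $\mu\leq1/6$, this is \eqref{eq:PowerLaw}.\qed
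\end{example}

\begin{proof}[Proof of Corollary \ref{cor:Dichotomy}]
Suppose that $G$ contains $\Z^d$ with finite index $k$, and let $\phi$ be as in the definition of polynomial decay. Convolution by $b=1-\phi^*\ast\phi$ is unitarily equivalent to multiplication by a $k\times k$ matrix $B(\xi)$ of trigonometric polynomials on $\T^d$, with $0\leq B\leq1$, and $m_b$ is the mean eigenvalue distribution of $B$. This operator is injective, so $\det B\not\equiv0$. By \eqref{eq:Sublevel},
\begin{equation*}
F_b(\lambda)\leq|\{\xi:\det B(\xi)\leq\lambda\}|\leq C\lambda^c,
\end{equation*}
and Lemma \ref{lem:Holder} gives polynomial decay.

Now suppose that $G$ is not virtually abelian. By Gromov's theorem \cite{Gromov}, it contains a torsion-free nilpotent subgroup which is not abelian. In this subgroup, choose a non-central element $y$ of the second center and an element $x$ which does not commute with $y$. Their commutator is central and of infinite order. Every non-trivial normal subgroup of $\HH$ meets its center, so $x$ and $y$ generate a copy of $\HH$. Extend the function $\phi=1-h/9$ of Example \ref{ex:Log} by zero to $G$. This changes neither its convolution powers nor $m_h$. By Theorem \ref{thm:Spectral}, $m_h$ has no atom at $0$. As the trace is faithful, convolution by $h$ is injective on $\ell^2(G)$, and hence $\phi$ strictly decreases the norm of every non-zero vector. However, $\|\phi^{(n)}\|_\infty\asymp(\log n)^{-2}$.
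\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:NS}]
The first assertion follows from Theorem \ref{thm:Spectral} with $a=1+x+y$. For the second, consider Example \ref{ex:Power} with $\beta=8\pm\sqrt2$, using $K=11$ and one integer $M$ which is large enough for both signs. We can write $16h=h_0+\beta h_1+\beta^2h_2$, where $h_0,h_1,h_2\in\Z[\HH]$ do not depend on $\beta$. Substitute for $\beta$ the symmetric matrix $\left(\begin{smallmatrix}9&1\\1&7\end{smallmatrix}\right)$, whose eigenvalues are $8\pm\sqrt2$. The resulting matrix over $\Z[\HH]$ is orthogonally equivalent to the direct sum of the two elements $16h$. By \eqref{eq:PowerLaw}, its invariant is the smaller of the numbers $2/(17\pm2\sqrt2)$.
\end{proof}

\section{Proof of Theorem \ref{thm:Spectral}}\label{sec:Proof}

The lower bound was proved in Example \ref{ex:Log}. For the upper bound, we fix a non-zero $a\in\C[\HH]$, scaled so that $\|a\|_1\leq1$, and use the notation of Section \ref{sec:Banded} with $h=a^*a$. Constants may depend on $a$ and on the exponents $s$ and $\beta$ below, but never on $\theta$, $\alpha$ or $n$. We write $\mathcal D=\{1,2,4,\dots\}$.

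\subsection{Gram determinants}

Write $a=\sum_kx^ka_k(y,z)$, let $k_0$ be the largest $k$ with $a_k\neq0$, and put $p(\theta,\alpha)=a_{k_0}(e^{2\pi i\theta},e^{2\pi i\alpha})$. The matrix $H_n$ is the Gram matrix of the vectors $v_0,\dots,v_{n-1}$, where $v_j=\pi(a)\delta_j$. The entry of $v_j$ at position $j+k_0$ is $p(\theta_j,\alpha)$, and each $v_i$ with $i<j$ vanishes there. Hence
\begin{equation}\label{eq:Gram}
|p(\theta_n,\alpha)|\leq\dist(v_n,\Span\{v_0,\dots,v_{n-1}\})\leq1 .
\end{equation}
The square of this distance is the factor by which $\det H_{n+1}$ differs from $\det H_n$. We define
\begin{equation*}
\kappa=\kappa(\alpha)=1-2\int_\T\log|p(\theta,\alpha)|\,d\theta\geq1 .
\end{equation*}
By \eqref{eq:Sublevel} and Jensen's inequality, $\kappa\in L^s(\T)$ for every $s<\infty$. Discarding a null set, we assume from now on that $\alpha$ is irrational and that $\kappa(\alpha)<\infty$. Then $\det H_n$ is a non-negative trigonometric polynomial in $\theta$ which is not identically zero and has degree at most $Cn$. Suppressing $\alpha$ from the notation, we set
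\begin{equation*}
\Phi_n(\theta)=\log\det H_n,\qquad f(n)=\int_\T\Phi_n\,d\theta,\qquad u_n=\Phi_n-f(n),
\end{equation*}
with $\Phi_0=0$. By \eqref{eq:Covariance},
\begin{equation*}
f(n+1)-f(n)=2\int_\T\log\dist(v_0,\Span\{v_{-n},\dots,v_{-1}\})\,d\theta .
\end{equation*}
These increments are non-increasing, so that $f$ is \emph{concave}. By \eqref{eq:Gram}, they lie in $[1-\kappa,0]$. If $\gamma$ denotes their limit, then $d(n)=f(n+1)-f(n)-\gamma$ decreases to $0$ and $d(0)\leq\kappa$. The two quantities to be compared are the \textbf{excess} and the \textbf{fluctuation}, defined by
\begin{equation*}
E(n)=f(n)-n\gamma=\sum_{j<n}d(j)\qquad\mbox{and}\qquad W(n)=1+\max_{m\leq n}\|u_m\|_{L^1(d\theta)}.
\end{equation*}
Both are non-decreasing in $n$. In view of Lemma \ref{lem:Log}(a), there is a constant $C_0$ for which
\begin{equation}\label{eq:Trivial}
E(n)\leq\kappa n\qquad\mbox{and}\qquad W(n)\leq C_0n
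\end{equation}
for all $n\geq1$. Finally, put
\begin{equation}\label{eq:Defect}
Y_{m,n}(\theta)=\Phi_m(\theta)+\Phi_n(\theta+m\alpha)-\Phi_{m+n}(\theta).
\end{equation}
The determinant of a positive matrix is at most the product of the determinants of two complementary principal blocks, so $Y_{m,n}\geq0$. Since $f(m+n)-f(n)\geq m\gamma$, and likewise with $m$ and $n$ exchanged,
\begin{equation}\label{eq:DefectMean}
\int_\T Y_{m,n}\,d\theta=f(m)+f(n)-f(m+n)\leq\min\{E(m),E(n)\}.
\end{equation}

\subsection{The fluctuation controls the excess}

\begin{lemma}\label{lem:Excess}
For all $n\geq1$,
\begin{equation*}
E(n)\leq C\sum_{m\in\mathcal D}\min\{1,n/m\}\,\big(\kappa+W(6m)\big).
\end{equation*}
\end{lemma}
\begin{proof}
We first bound the rank of an array of determinants. Fix a $\theta$ for which all of the blocks $H_I$ are invertible, and put $D(\ell_1,\ell_2)=\det H_{[-\ell_1,\ell_2)}$ for $\ell_1,\ell_2\geq r$. We have
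\begin{equation*}
H_{[-\ell_1,\ell_2)}=\left(H_{[-\ell_1,0)}\oplus H_{[0,\ell_2)}\right)+B,
\end{equation*}
where $B$ is supported on $[-r,r)^2$ and does not depend on $\ell_1$ or $\ell_2$. Let $G^-_{\ell_1}$ and $G^+_{\ell_2}$ be the compressions of the inverses of the two blocks to $[-r,0)$ and $[0,r)$. Then
\begin{equation*}
D(\ell_1,\ell_2)=\det H_{[-\ell_1,0)}\cdot\det H_{[0,\ell_2)}\cdot\det\left(I_{2r}+B\,(G^-_{\ell_1}\oplus G^+_{\ell_2})\right).
\end{equation*}
The last factor is a polynomial of degree at most $r$ in the entries of $G^-_{\ell_1}$, with coefficients which do not depend on $\ell_1$. Hence the array $D(\ell_1,\ell_2)$ has rank at most $R$, where $R\geq1$ depends only on $r$.

Next, given integers $m\geq1$ and $\ell\geq Rm+2r$, we put $\delta(\ell)=2f(\ell)-f(\ell-m)-f(\ell+m)\geq0$ and claim that
\begin{equation}\label{eq:SecondDifference}
\delta(\ell)\leq CW(2\ell).
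\end{equation}
To see this, consider the matrix with entries
\begin{equation*}
D_{ij}=D(r+im,\ \ell-r+(j-R)m),\qquad0\leq i,j\leq R.
\end{equation*}
It is singular and its entries are positive. Therefore
\begin{equation}\label{eq:Singular}
\prod_iD_{i,R-i}\leq\sum_\sigma\prod_iD_{i,\sigma(i)},
\end{equation}
where the sum is over all permutations other than $i\mapsto R-i$. By \eqref{eq:Covariance}, $\log D_{ij}=f(\ell+(i+j-R)m)+u_{ij}$, where $u_{ij}$ is a translate of some $u_k$ with $k\leq2\ell$. The function
\begin{equation*}
\omega(k)=f(\ell)+\frac k2\big(f(\ell+m)-f(\ell-m)\big)-f(\ell+km),\qquad|k|\leq R,
\end{equation*}
is convex, with $\omega(0)=0$ and $\omega(\pm1)=\delta(\ell)/2$. Thus $\omega(k)\geq\delta(\ell)/2$ for all integers $k\neq0$. For each $\sigma$ in \eqref{eq:Singular}, the integers $k_i=i+\sigma(i)-R$ have sum zero and at least two of them are non-zero, so that
\begin{equation*}
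\sum_if(\ell+k_im)=(R+1)f(\ell)-\sum_i\omega(k_i)\leq(R+1)f(\ell)-\delta(\ell).
\end{equation*}
Taking logarithms in \eqref{eq:Singular}, we obtain $\delta(\ell)\leq\log((R+1)!)+2\sum_{i,j}|u_{ij}|$ for almost every $\theta$. Integration in $\theta$ gives \eqref{eq:SecondDifference}.

Now let $n\geq\max\{2R,4r\}$ and take $m=\lfloor n/(2R)\rfloor\geq n/(4R)$. Observe that
\begin{equation*}
\delta(\ell)=\sum_{j=\ell-m}^{\ell-1}d(j)-\sum_{j=\ell}^{\ell+m-1}d(j).
\end{equation*}
We add \eqref{eq:SecondDifference} over $\ell=n,n+m,n+2m,\dots$, stopping at the first $\ell\geq2n$. There are at most $4R+2$ terms, and $\ell\leq3n$ in each. The sum telescopes and, because $d$ is non-increasing, it is at least $m(d(n)-d(2n))$. For the finitely many remaining $n$ we use $d(n)\leq\kappa$. Consequently,
\begin{equation}\label{eq:Slope}
d(n)-d(2n)\leq\frac Cn\big(\kappa+W(6n)\big)
\end{equation}
for all $n\geq1$. Finally, for $j\geq1$ we have $d(j)\leq\sum_{m\in\mathcal D,\,2m>j}(d(m)-d(2m))$, and so
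\begin{equation*}
E(n)\leq\kappa+\sum_{m\in\mathcal D}\min\{n,2m\}\big(d(m)-d(2m)\big).
\end{equation*}
The lemma follows from \eqref{eq:Slope}.
\end{proof}

\subsection{Averaging over the frequency}

By a \textbf{denominator} of $\alpha$, we mean the denominator of a convergent of its continued fraction. Recall that $1$ is a denominator, and that $\dist(q\alpha,\Z)<1/q'$ whenever $q<q'$ are consecutive denominators. We put $Z=W+E$. The next lemma bounds the fluctuation at one scale by the excess and the fluctuation at a smaller scale.

\begin{lemma}\label{lem:Shift}
There is a constant $C_1\geq C_0$ such that, for all $n\geq1$ and all denominators $q$ of $\alpha$,
\begin{equation*}
W(n)\leq2Z(q)+C_1n/q.
\end{equation*}
\end{lemma}
\begin{proof}
Let $1\leq m\leq n$ and $0\leq j<q$. Using \eqref{eq:Defect} to express $\Phi_{m+j}$ in two ways, we find that
\begin{equation*}
u_m(\theta+j\alpha)-u_m(\theta)=u_j(\theta+m\alpha)-u_j(\theta)+Y_{j,m}(\theta)-Y_{m,j}(\theta).
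\end{equation*}
By \eqref{eq:DefectMean}, the right-hand side has $L^1$ norm at most $2(W(q)-1)+2E(q)$. We average over $j$. By Lemma \ref{lem:Log}(c), the average of the functions $u_m(\cdot+j\alpha)$ has $L^1$ norm at most $Cm/q$, and the assertion follows.
\end{proof}

\noindent Applying the two preceding lemmas in turn, we can improve \eqref{eq:Trivial} repeatedly. This leads to the central estimate of the proof.

\begin{proposition}\label{prop:Moments}
For each $s>1$ and all $n\geq1$,
\begin{equation*}
\int_\T Z(n)^s\,d\alpha\leq Cn^{s-1}.
\end{equation*}
\end{proposition}
\begin{proof}
For $K\geq1$, write $|X|_K=|X\cap\{\alpha:\kappa(\alpha)\leq K\}|$. The constants $C$ in this proof do not depend on $K$. We extend $Z$ to positive real numbers by $Z(V)=Z(\lfloor V\rfloor)$ for $V\geq1$ and $Z(V)=0$ for $V<1$. We claim that, for all $n\geq1$ and $t,V>0$,
\begin{equation}\label{eq:Basic}
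|\{W(n)>t\}|_K\leq\frac{4C_1n}{tV}+|\{Z(V)>t/4\}|_K.
\end{equation}
By \eqref{eq:Trivial} we may assume that $t\leq C_0n$, so that $U=2C_1n/t\geq2$. We may also assume that $V>U$, for otherwise the right-hand side exceeds $1$. If $\alpha$ has a denominator in $(U,V]$ and $Z(V)\leq t/4$, then $W(n)\leq t$ by Lemma \ref{lem:Shift}. If $\alpha$ has no denominator in $(U,V]$, then $\dist(q\alpha,\Z)<1/V$ for some $1\leq q\leq U$, and such $\alpha$ form a set of measure at most $2U/V$. This proves \eqref{eq:Basic}.

For $0<\beta\leq1$, let $\Lambda_K(\beta)\in[0,\infty]$ be the least constant for which
\begin{equation*}
|\{W(n)>t\}|_K\leq\Lambda_K(\beta)\,n^\beta t^{-1-\beta}
\end{equation*}
for all $n\geq1$ and $t>0$. By \eqref{eq:Trivial}, $Z(V)\leq(C_0+K)V$ when $\kappa\leq K$. Taking $V=t/(4C_0+4K)$ in \eqref{eq:Basic}, we see that $\Lambda_K(1)<\infty$.

Suppose that $\Lambda=\Lambda_K(\beta)$ is finite, and put $\beta'=\beta/(1+\beta)$. On the set $\{\kappa\leq K\}$, the weak $L^{1+\beta}$ quasi-norm of $\kappa+W(6m)$ is at most $C(1+\Lambda)^{1/(1+\beta)}m^{\beta'}$. Since $1+\beta>1$, this quasi-norm is equivalent to a norm \cite[Chapter V]{SW}. Since $0<\beta'<1$, we have $\sum_{m\in\mathcal D}\min\{1,V/m\}m^{\beta'}\leq CV^{\beta'}$. Lemma \ref{lem:Excess} therefore gives
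\begin{equation*}
|\{Z(V)>t/4\}|_K\leq C(1+\Lambda)V^\beta t^{-1-\beta}.
\end{equation*}
We insert this in \eqref{eq:Basic} and choose
\begin{equation*}
V=t\left(\frac n{(1+\Lambda)t}\right)^{1/(1+\beta)}.
\end{equation*}
Both terms are then at most $C(1+\Lambda)^{1/(1+\beta)}n^{\beta'}t^{-1-\beta'}$, and so
\begin{equation}\label{eq:Bootstrap}
\Lambda_K\left(\frac\beta{1+\beta}\right)\leq C\big(1+\Lambda_K(\beta)\big)^{1/(1+\beta)}.
\end{equation}

Because $W(n)\leq C_0n$, we also have $\Lambda_K(1)\leq C_0^{1/2}\Lambda_K(1/2)$. With \eqref{eq:Bootstrap}, this gives $\Lambda_K(1)\leq C(1+\Lambda_K(1))^{1/2}$. As $\Lambda_K(1)$ is finite, it is bounded independently of $K$. By \eqref{eq:Bootstrap} and induction, the same is true of $\Lambda_K(1/k)$ for each positive integer $k$. Letting $K\to\infty$, we conclude that
\begin{equation*}
|\{W(n)>t\}|\leq Cn^\beta t^{-1-\beta}
\end{equation*}
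for each $\beta=1/k$. Given $s>1$, we choose such a $\beta<s-1$ and obtain
\begin{equation*}
\int_\T W(n)^s\,d\alpha\leq Cn^\beta\int_0^{C_0n}t^{s-2-\beta}\,dt\leq Cn^{s-1}.
\end{equation*}
Finally, Lemma \ref{lem:Excess} and Minkowski's inequality give
\begin{equation*}
\|E(n)\|_{L^s(d\alpha)}\leq C\sum_{m\in\mathcal D}\min\{1,n/m\}\,m^{1-1/s}\leq Cn^{1-1/s}.\qedhere
\end{equation*}
\end{proof}

\begin{corollary}\label{cor:Defect}
Put $Y_n=Y_{n,n}$. For each $s>1$ and all $n\geq1$,
\begin{equation*}
\iint_{\T^2}Y_n^s\,d\theta\,d\alpha\leq Cn^{s-1}.
\end{equation*}
\end{corollary}
\begin{proof}
By \eqref{eq:Defect} and \eqref{eq:DefectMean}, $0\leq Y_n(\theta)\leq E(n)+u_n(\theta)+u_n(\theta+n\alpha)-u_{2n}(\theta)$. In view of Lemma \ref{lem:Log}(b),
\begin{equation*}
\int_\T Y_n^s\,d\theta\leq CE(n)^s+Cn^{(s-1)/2}W(2n)^{(s+1)/2}.
\end{equation*}
We integrate in $\alpha$ and apply Proposition \ref{prop:Moments} with the exponents $s$ and $(s+1)/2$.
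\end{proof}

\subsection{Counting small eigenvalues}

The quantity $Y_n$ measures how far an eigenvalue can fall when two adjacent blocks are joined.

\begin{lemma}\label{lem:Joining}
For all $n\geq1$ and $\lambda,t>0$,
\begin{equation*}
\mathcal N_{2n}(\lambda)\leq\mathcal N_n(\lambda)+\frac rn\qquad\mbox{and}\qquad\mathcal N_{2n}\left(\tfrac12e^{-t}\lambda\right)\leq\mathcal N_n(\lambda)+\frac rn\,|\{(\theta,\alpha):Y_n>t\}|.
\end{equation*}
\end{lemma}
\begin{proof}
Let $H'=H_{[0,n)}\oplus H_{[n,2n)}$, which is invertible almost everywhere, and let $N'(\lambda)$ be the number of its eigenvalues in $[0,\lambda]$. By \eqref{eq:Covariance}, the mean of $N'(\lambda)$ is $2n\mathcal N_n(\lambda)$. The matrix $H_{2n}-H'$ has rank at most $2r$, so $N_{2n}(\lambda)\leq N'(\lambda)+2r$. This gives the first inequality. For the second, observe that
\begin{equation*}
(H')^{-1/2}H_{2n}(H')^{-1/2}=\begin{pmatrix}I&X\\X^*&I\end{pmatrix}
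\end{equation*}
for some matrix $X$. The eigenvalues of the right-hand side are $1\pm\rho_i$, where the $\rho_i\in[0,1)$ are the singular values of $X$, and its determinant is $\prod_i(1-\rho_i^2)=e^{-Y_n}$. Thus $1-\rho_i\geq e^{-Y_n}/2$ for every $i$, that is, $H_{2n}\geq\frac12e^{-Y_n}H'$. Where $Y_n\leq t$, it follows that $N_{2n}(\frac12e^{-t}\lambda)\leq N'(\lambda)$. Elsewhere we use the rank bound.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:Spectral}]
It suffices to show that $F_h(e^{-L})\leq CL^{-2}$ for all large $L$. For $n\in\mathcal D$, put
\begin{equation*}
t_n=\frac L{60}\min\left\{\frac nL,\frac Ln\right\}^{1/4},
\end{equation*}
so that $\sum_{n\in\mathcal D}t_n\leq L/4$. We apply Chebyshev's inequality and Corollary \ref{cor:Defect}, with $s=3$ when $n\leq L$ and with $s=3/2$ when $n>L$. The result is
\begin{equation*}
\frac1n|\{Y_n>t_n\}|\leq\begin{cases}Cn\,t_n^{-3}\leq CL^{-2}(n/L)^{1/4}&\mbox{if }n\leq L,\\[2pt] Cn^{-1/2}t_n^{-3/2}\leq CL^{-2}(L/n)^{1/8}&\mbox{if }n>L.\end{cases}
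\end{equation*}
The sum of these quantities over $n\in\mathcal D$ is at most $CL^{-2}$.

Define $\lambda_1=e^{-L/2}$ and $\lambda_{2n}=\frac12e^{-t_n}\lambda_n$ for $n\in\mathcal D$, and let $\bar n$ be the least element of $\mathcal D$ with $\bar n\geq L^2$. For large $L$, we have $\lambda_{\bar n}\geq e^{-3L/4}/\bar n\geq2e^{-L}$. By \eqref{eq:Gram} and \eqref{eq:Sublevel},
\begin{equation*}
\mathcal N_1(\lambda_1)\leq|\{|p|^2\leq e^{-L/2}\}|\leq Ce^{-cL}.
\end{equation*}
We use the second inequality of Lemma \ref{lem:Joining} for $n<\bar n$ and the first for $n\geq\bar n$. For every $m\in\mathcal D$ with $m\geq\bar n$, this yields
\begin{equation*}
\mathcal N_m(2e^{-L})\leq Ce^{-cL}+r\sum_{n\in\mathcal D}\frac1n|\{Y_n>t_n\}|+\frac{2r}{\bar n}\leq\frac C{L^2}.
\end{equation*}
An appeal to Lemma \ref{lem:Counting} completes the proof.
\end{proof}

\appendix
\section{Appendix}

This appendix contains the facts about trigonometric polynomials which were used above. The first is the standard sublevel estimate \cite[Chapter 3]{EW}: for each non-zero trigonometric polynomial $p$ on $\T^d$, there are $C,c>0$ such that
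\begin{equation}\label{eq:Sublevel}
|\{|p|\leq\epsilon\}|\leq C\epsilon^c
\end{equation}
for all $\epsilon>0$. Part (b) of the next lemma is a form of the Erd\H{o}s--Tur\'an inequality, and its proof through the conjugate function follows an idea of Ganelius \cite{Ganelius}.

\begin{lemma}\label{lem:Log}
Let $T$ be a non-zero trigonometric polynomial on $\T$ of degree at most $k$, where $k\geq1$, and put $u=\log|T|-\int_\T\log|T|$. Then the following hold, with $C$ depending only on $s$.
\begin{enumerate}[label=(\alph*)]
\item $\|u\|_1\leq\pi k$.
\item For each $s>1$, $\|u\|_s^s\leq Ck^{(s-1)/2}\|u\|_1^{(s+1)/2}$.
\item If $q$ is a denominator of the irrational number $\alpha$, then $\big\|\sum_{j=0}^{q-1}u(\cdot+j\alpha)\big\|_1\leq4\pi k$.
\end{enumerate}
\end{lemma}
\begin{proof}
Factoring $T$ and reflecting roots in the unit circle, we write $u$ as a sum of at most $2k$ functions $\log|1-\zeta e^{2\pi i\theta}|$ with $|\zeta|\leq1$. The conjugate function $\widetilde u$ is the sum of the corresponding functions $\arg(1-\zeta e^{2\pi i\theta})$. Each of these has mean zero and is bounded by $\pi/2$. Its derivative is
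\begin{equation*}
2\pi\left(1-\operatorname{Re}\frac1{1-\zeta e^{2\pi i\theta}}\right)\leq\pi,
\end{equation*}
and its only possible discontinuity is a downward jump. Thus $\|\widetilde u\|_\infty\leq\pi k$, the function $2\pi k\theta-\widetilde u(\theta)$ is non-decreasing, and $\widetilde u$ has total variation at most $4\pi k$ on $\T$.

Part (a) follows from $\|u\|_1\leq\|u\|_2=\|\widetilde u\|_2$. The Denjoy--Koksma inequality \cite[VI.3]{Herman} states that $|\sum_{j<q}g(\theta+j\alpha)|\leq\operatorname{Var}(g)$ for every function $g$ of bounded variation and mean zero. Applying it to $\widetilde u$, and comparing $L^2$ norms in the same way, we obtain (c).

For (b), let $M=\|\widetilde u\|_\infty$. By the monotonicity just noted, $|\widetilde u|\geq M/3$ on an interval of length $cM/k$. Kolmogorov's inequality $|\{|\widetilde u|>t\}|\leq C\|u\|_1/t$ therefore gives $M^2\leq Ck\|u\|_1$. It also gives
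\begin{equation*}
\|\widetilde u\|_s^s\leq C\|u\|_1\int_0^Mt^{s-2}\,dt\leq C\|u\|_1M^{s-1}.
\end{equation*}
By the theorem of M. Riesz, $\|u\|_s\leq C\|\widetilde u\|_s$, and (b) follows. These two classical theorems can be found in \cite{Zygmund}.
\end{proof}

\end{document}
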